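\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hu}{Hu}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\title{Semistable reduction of morphisms in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the semistable reduction conjecture of Abramovich and Karu for projective morphisms in positive and mixed characteristic, over bases of any dimension, when the residue characteristic exceeds an explicit bound depending only on the dimensions. The base is altered, and the total space is changed only birationally. The proof uses geometric invariant theory to construct a fibration by curves which is tamely ramified at all discrete valuations centred on the base.
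\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $f:X\to B$ be a surjective projective morphism of integral schemes whose generic fibre is geometrically integral of dimension $d$, and put $b=\dim B$. Abramovich and Karu \cite{AK} conjectured that $f$ becomes semistable after an alteration $B'\to B$ and a modification of the main component of $X\times_BB'$. This means that source and target become regular, and that the morphism is locally a product of maps $(t_1,\dots,t_j)\mapsto t_1\cdots t_j$ and a smooth map. They worked over $\mathbf C$; the statement in all characteristics is Conjecture 1.1 of \cite{ALT}. The main known cases are the following.
\begin{enumerate}
\item[(1)] In characteristic zero the conjecture holds. The case $b=1$ is in \cite{KKMS}. In general, $f$ was made log smooth in \cite{AK}, and the remaining combinatorial problem was solved by Adiprasito, Liu and Temkin \cite{ALT}.
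\item[(2)] In any characteristic, a family of curves becomes nodal after an alteration of the base, by de Jong \cite{dJ}.
\end{enumerate}
For $d\ge2$ and residue characteristic $p$, there are two substitutes.
\begin{enumerate}
\item[(3)] One can make $f$ log smooth if the generic fibre may be altered as well. Following de Jong, Gabber and Illusie--Temkin \cite{IT}, Temkin \cite{Tem} showed that alterations of $p$-power degree suffice.
\item[(4)] One can treat primes which are large with respect to the particular family, by spreading out (1) or, for hyperbolic polycurves over a trait, by a theorem of Saito \cite{Sai}.
\end{enumerate}

Our aim is to prove the conjecture for all primes above a bound that does not depend on the family. Put
\[
M(d,b)=30\,d^2\,(d+1)!\,(4d+2b+2)^d .
\]
We show that the conjecture holds for $p>M(d,b+1)$ when $B$ is projective over an algebraically closed field of characteristic $p$, or flat and projective over a complete discrete valuation ring of mixed characteristic with such a residue field (Theorem \ref{semistable}). Its log smooth form is proved more generally over perfect fields and over rings such as $\ZZ[1/M(d,b)!]$ (Theorems \ref{main} and \ref{field}).

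The article is arranged as follows. In Section 1 we express local intersection numbers through resultants, and bound them by the orders of vanishing of the Chow and Hurwitz forms (Proposition \ref{bezout}).

In Section 2 we construct, over an alteration of $B$, a projective model on all of whose fibres these orders are at most $30d^2d!$ (Theorem \ref{model}). That Chow semistability bounds multiplicities in terms of the dimension is an idea of Mumford \cite{Mum}. Our generic fibre need not be stable, but a weaker inequality always holds (Proposition \ref{weight}), and it is enough.

In Section 3 we construct a projection to $\PP^d$ for which the inertia groups have orbits of size at most $M(d,b)$, both on the fibres and on the branch divisor viewed over $\PP^{d-1}$ (Theorem \ref{tame}). One projection has to serve all points of $B$. We therefore allow it to have base points on special fibres, and prove that the unsuitable projections have codimension greater than $b$.

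In Section 4 we deduce the main theorems by induction on $d$. The induction is that of Bogomolov--Pantev \cite{BP} and Abramovich--de Jong \cite{AdJ}, with Gabber's theorem on tame quotients. Section 5 compares the results with those of Mumford and Temkin.

We do not settle the conjecture for small primes. As in \cite{AK}, our modification need not be an isomorphism over the smooth locus of $f$.

Throughout, $\Lambda$ is an excellent Dedekind domain of characteristic zero, and a \emph{base} is an integral scheme flat and projective over $\Lambda$. Alterations are projective and have integral source. The symbol $\doteq$ means equality up to a nonzero constant.

\section{Resultants and the Hurwitz form}

We begin this section by recalling resultants. We then use them to bound certain local intersection numbers. We work over an algebraically closed field $k$. Let $W$ be a vector space of dimension $n>d\ge1$, and let $\PP(W)$ be the projective space whose linear forms are $W$.

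\begin{defi}
Let $Z$ be an effective $e$-cycle on a projective scheme, and let $V_0,\dots,V_e$ be vector spaces, each generating a line bundle on that scheme. The equations $s_0(z)=\dots=s_e(z)=0$ define a vector bundle over each component of $Z$, hence a cycle on $|Z|\times\prod V_i$. Its direct image in $\prod V_i$ is an effective divisor. The \emph{resultant} $\Res_Z(s_0,\dots,s_e)$ is an equation of this divisor.
\end{defi}

We use the following standard properties (\cite[Chapter 3]{GKZ}, \cite{Rem}, and \cite[\S20.3]{Ful} for specialization).
\begin{enumerate}
\item[(R1)] If the $s_i$ have no common zero on $|Z|$, then $\Res_Z(s_0,\dots,s_e)\ne0$. The converse holds if the line bundles are ample.
\item[(R2)] If $\dv s_e$ meets $Z$ properly, then $\Res_Z(-,s_e)\doteq\Res_{Z\cdot\dv s_e}$. For a zero-cycle $\sum n_P[P]$ the resultant is $\prod s(P)^{n_P}$.
\item[(R3)] The resultant is multiplicative in each argument. If all the $V_i$ are pulled back by a morphism $g$, then $\Res_Z\doteq\Res_{g_*Z}$.
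\item[(R4)] Over a discrete valuation ring, the primitive multiple of the resultant of a cycle reduces to the resultant of its specialization.
\end{enumerate}

\begin{con}
Let $\Fl(W)$ be the variety of pairs $(x,T)$, where $T\subset\PP(W)$ is a $d$-plane and $x\in T$. Let $\pr:\Fl(W)\to\PP(W)$ be the projection. A smooth $d$-dimensional $X\subset\PP(W)$ lifts by its tangent planes to $\widehat X\subset\Fl(W)$.

For $F=(F_0,\dots,F_d)\in(\Sym^qW)^{d+1}$ put
\[
J_F=dF_0\wedge\dots\wedge dF_d\in\textstyle\bigwedge^{d+1}W\otimes\Sym^{(d+1)(q-1)}W .
\]
This space generates a line bundle on $\Fl(W)$. The value of $J_F$ at $(x,T)$ is the Jacobian at $x$ of the restriction of $F$ to the cone over $T$. If $y\in W^{d+1}$ and $F=G(y)$ for forms $G_i$ in $d+1$ variables, the chain rule gives
\begin{equation}\label{chain}
J_F=J_y\cdot J_G(y),
\end{equation}
where $J_G$ is the usual Jacobian determinant. In characteristic zero, if $F$ defines a finite morphism $X\to\PP^d$, its ramification divisor is $\dv J_F$.
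\end{con}

\begin{defi}
Let $Z$ be an effective $e$-cycle on $\PP(W)$ or $\Fl(W)$, and let $\xi\in\PP(W)$. Regard $\Res_Z(s_1,\dots,s_e,\ell)$ as a polynomial in $\ell\in W$. We denote by $i_\xi(Z;s_1,\dots,s_e)$ the exponent of the linear form $\ell(\xi)$ in it, with the value $\infty$ if the polynomial is zero.
\end{defi}

The function $i_\xi$ is upper semicontinuous in $(s_1,\dots,s_e)$. By (R2) it is the usual intersection multiplicity for a proper intersection in $\PP(W)$. In general the polynomial is a constant times a product of forms $\ell(\xi)$ with $\xi$ in the image of $|Z|$, since this is a closed condition which holds for general $s_i$.

\begin{defi}
For an effective $e$-cycle $Z$ on $\PP(W)$ and an effective $d$-cycle $\widehat Y$ on $\Fl(W)$, define polynomials in vectors $y_i\in W$ by
\[
\Ch_Z=\Res_Z(y_0,\dots,y_e),\qquad \Hu_{\widehat Y}=\Res_{\widehat Y}(y_1,\dots,y_d,J_{(y_0,\dots,y_d)}).
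\]
If $Y=\pr_*\widehat Y$ and $H$ is an effective $(d-1)$-cycle on $\PP(W)$, we put
\[
\Phi(\widehat Y,H)=\Ch_Y\cdot\Ch_H\cdot\Hu_{\widehat Y},
\]
with disjoint sets of variables in the three factors.

Let $\Phi$ be any polynomial in several vectors of $W$. Given a basis $(f_j)$ of $W$ and $a\in\mathbf N^n$, let $t^a$ send $f_j$ to $t^{a_j}f_j$, and put $|a|=\sum a_j$. Let $\ord_a\Phi$ be the order in $t$ of $\Phi$ after $t^a$ is applied to all its arguments. Let $\ord_\xi\Phi$ be the order of $\Phi$ along the subspace where all arguments vanish at $\xi$. This is $\ord_a\Phi$ for $a=(1,0,\dots,0)$ and a suitable basis.
\end{defi}

Here $\Ch_Z$ is the Chow form, and $\Hu$ is, up to a Chow factor, the Hurwitz form of \cite{Pau,Stu}.

\begin{lem}\label{nonzero}
For general $y\in W^{d+1}$, the sections $y_1,\dots,y_d,J_y$ have no common zero on $|\widehat Y|$. In particular $\Hu_{\widehat Y}\neq0$.
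\end{lem}
\begin{proof}
Their vanishing at a given point of $\Fl(W)$ is a condition of codimension $d+1$ on $y$, and $\dim|\widehat Y|\le d$.
\end{proof}

\begin{prop}\label{bezout}
Suppose that $\ord_\xi\Phi(\widehat Y,H)\le\mu$. Let $y\in W^{d+1}$ be general subject to $y_1(\xi)=\dots=y_d(\xi)=0$, and put $P=\pr_*(\widehat Y\cdot\dv J_y)$. Let $(Z,e)$ be one of $(Y,d)$, $(H,d-1)$, $(P,d-1)$. If $g_1,\dots,g_e$ are forms in $y_0,\dots,y_e$ with finitely many common zeros in $\PP^e$, then
\[
i_\xi(Z;g_1,\dots,g_e)\le\mu\prod\deg g_j .
\]
\end{prop}
\begin{proof}
The flag $\langle y_0,\dots,y_{d-1}\rangle\subset\langle y_0,\dots,y_d\rangle$ is a general flag in $W$. Hence $\dv J_y$ meets $\widehat Y$ properly, and $y_0,\dots,y_e$ have no common zero on $|Z|$; for $Z=P$ this is Lemma \ref{nonzero}. They thus define a finite map $|Z|\to\PP^e$. By the projection formula, $i_\xi(Z;g_1,\dots,g_e)$ is the product of $i_\xi(Z;y_1,\dots,y_e)$ and the intersection multiplicity of the $g_j$ at $(1:0:\dots:0)$. By B\'ezout's theorem it remains to show that $i_\xi(Z;y_1,\dots,y_e)\le\mu$.

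Let $\Psi\neq0$ be a polynomial in vectors of $W$ which is invariant under $\mathrm{SL}_j$ acting on $j$ of its arguments $z_1,\dots,z_j$. Its initial form along the subspace $S=\{z_1(\xi)=\dots=z_j(\xi)=0\}$ is an invariant polynomial on $S\times k^j$, homogeneous of degree at most $\ord_\xi\Psi$ in the second factor. By invariance it does not vanish identically on $S\times\{(0,\dots,0,1)\}$. So if we replace $z_j$ by $z_j+uy_0$ at a general point of $S$, we get a polynomial in $u$ of order at most $\ord_\xi\Psi$.

For $Z=Y$ or $H$, apply this to $\Ch_Z(y_1,\dots,y_e,\ell+uy_0)$, with $\ell$ general vanishing at $\xi$. For $Z=P$, apply it to
\[
\Hu_{\widehat Y}(y_0,\dots,y_{d-1},y_d+uy_0)\doteq\Res_P(y_1,\dots,y_{d-1},y_d+uy_0).
\]
In each case the order in $u$ is at least $i_\xi(Z;y_1,\dots,y_e)$ and at most $\mu$.
\end{proof}

\section{Models with bounded orders}

This section has two parts. The first is an inequality for $\Phi$ in characteristic zero. The second turns it into a bound on all fibres of a model over a base. We put $c=15d^2d!$.

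\begin{prop}\label{weight}
Let $X$ be a smooth connected projective variety of dimension $d\geq1$ over an algebraically closed field of characteristic zero. Let $H$ be a reduced normal crossings divisor and $L$ an ample line bundle. For $m\gg0$, embed $X$ by $W=H^0(X,L^m)$. Then
\[
\ord_a\Phi(\widehat X,H)\le c\,|a|
\]
for every basis of $W$ and every $a\in\mathbf N^n$.
\end{prop}

The proof uses a form of Kempf--Ness convexity, which for Chow forms appears in \cite{Don}. Let $Z$ be an effective $e$-cycle on a complex projective variety, and let $V_0,\dots,V_e$ be hermitian. In each $V_i$ choose an orthonormal basis $(f_{ij})_j$ with weights $a_{ij}\in\mathbf N$. Let $\omega_i$ be the associated Fubini--Study form, and put $h_i=\sum_ja_{ij}|f_{ij}|^2/\sum_j|f_{ij}|^2$.

\begin{lem}\label{convex}
The order in $t$ of $\Res_Z(t^{a_0}s_0,\dots,t^{a_e}s_e)$ is at most $\sum_i\int_Zh_i\bigwedge_{j\ne i}\omega_j$.
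\end{lem}
\begin{proof}
For $\tau\in\mathbf R^{e+1}$, let $E(\tau)$ be the expectation of $\log|\Res_Z(e^{-\tau_0a_0}s_0,\dots,e^{-\tau_ea_e}s_e)|$ for independent standard Gaussian vectors $s_i$. For complex $\tau$ this is plurisubharmonic and independent of $\operatorname{Im}\tau$, so $E$ is convex. Suppose that only $\tau_i$ is nonzero. Factor the resultant in $s_i$ by (R2), integrate over $s_i$, and apply Crofton's formula to the other sections. This gives
\[
E(\tau)-E(0)=\frac12\int_Z\log\frac{\sum_je^{-2\tau_ia_{ij}}|f_{ij}|^2}{\sum_j|f_{ij}|^2}\bigwedge_{j\ne i}\omega_j .
\]
Hence $\partial_iE(0)=-\int_Zh_i\bigwedge_{j\ne i}\omega_j$. A convex function is differentiable wherever its partial derivatives exist, so $E(\sigma,\dots,\sigma)\ge E(0)+\sigma\sum_i\partial_iE(0)$. If $\nu$ is the order in question, then $E(\sigma,\dots,\sigma)\le-\nu\sigma+O(1)$ as $\sigma\to+\infty$. The lemma follows.
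\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
For given $m$ and $a$, the bases violating the inequality form an algebraic variety. So we may work over $\mathbf C$. Give $L$ a metric with positive Chern form $\omega$, and put $\|f\|^2=\int_X|f|^2\omega^d$ on $W$. The number $\ord_a$ depends only on the $\mathbf C[[t]]$-lattice spanned by the $t^{a_j}f_j$. By the Gram--Schmidt process, in order of increasing weights, we may assume that $(f_j)$ is orthonormal.

By the theorem of Tian and Zelditch \cite{Zel},
\[
\rho:=\sum|f_j|^2=\frac{m^d}{d!}\bigl(1+O(m^{-1})\bigr)
\]
in the $C^\infty$ topology. Thus the Fubini--Study form $\omega_m$ satisfies $\omega_m/m\to\omega$ in $C^\infty$. All error terms below are independent of the basis and of $a$. With $h=\sum a_j|f_j|^2/\rho$, we have $\int_Xh\,\omega_m^d=(1+o(1))\,d!\,|a|$. Lemma \ref{convex} gives
\begin{equation}\label{e1}
\ord_a\Ch_X\le(1+o(1))(d+1)\,d!\,|a| .
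\end{equation}

Next consider $H$. Around any $x\in X$ there are coordinates and a frame in which the metric of $L$ has weight $\pi|z|^2+O(|z|^3)$, uniformly in $x$. The submean inequality on the ball $B_x$ of radius $m^{-1/2}$ gives
\[
|f(x)|^2\le(1+o(1))\,e^\pi(m/\pi)^d\int_{B_x}|f|^2\omega^d .
\]
For large $m$ such a ball meets at most $d$ branches of $H$, so $\int_{H\cap B_x}\omega^{d-1}\le(1+o(1))\,d\,(\pi/m)^{d-1}$. As $e^\pi/\pi<8$, Fubini's theorem yields $\int_H|f|^2\omega^{d-1}\le8dm\|f\|^2$. Therefore
\begin{equation}\label{e2}
\ord_a\Ch_H\le d\int_Hh\,\omega_m^{d-1}\le(1+o(1))\,8d^2\,d!\,|a| .
\end{equation}

Finally let $R=\Res_{\widehat X}(\ell_1,\dots,\ell_d,J)$, with independent arguments $\ell_i\in W$ and $J\in\bigwedge^{d+1}W$. After applying $t^a$, its leading coefficient in $t$ is the resultant of a $d$-cycle on $\Fl(W)$, by (R4). By Lemma \ref{nonzero} this coefficient stays nonzero under the substitution $\ell_i=y_i$, $J=J_y$. So $\ord_a\Hu_{\widehat X}$ is the order of $R$.

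The wedges $f_I$ form an orthonormal basis of $\bigwedge^{d+1}W$, with weights $\sum_{j\in I}a_j$. Let $\omega'$ and $h'$ be the corresponding form and function on $X$. In local coordinates and a local frame, the Cauchy--Binet formula reads
\[
\sum_I|f_I|^2=\Bigl(\sum_j|f_j|^2\Bigr)^{d+1}\det\Bigl(\partial_\alpha\bar\partial_\beta\log\sum_j|f_j|^2\Bigr).
\]
Hence $\omega'=(d+1)\omega_m-\mathrm{Ric}(\omega_m)\le(d+1+o(1))\,\omega_m$. Now replace $f_j$ by $e^{-\sigma a_j}f_j$ in this identity and take the logarithmic derivative at $\sigma=0$. We find that $h'-(d+1)h$ is a constant multiple of the $\omega_m$-Laplacian of $h$, so $\int_Xh'\omega_m^d=(d+1)\int_Xh\,\omega_m^d$. Lemma \ref{convex} gives
\begin{equation}\label{e3}
\ord_a\Hu_{\widehat X}\le d\int_Xh\,\omega_m^{d-1}\omega'+\int_Xh'\omega_m^d\le(1+o(1))(d+1)^2\,d!\,|a| .
\end{equation}
Since $(d+1)+8d^2+(d+1)^2\le14d^2$, adding \eqref{e1}--\eqref{e3} proves the proposition.
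\end{proof}

To work over a base of any dimension we need the following lemma. The use of a flag to remove strictly semistable points is due to Seshadri \cite{Ses72}.

\begin{lem}\label{git}
Let $V$ be a representation of $G=\mathrm{SL}_n$ on a finite free $\ZZ$-module, and let $Q$ be its space of lines. Let $B$ be a base with function field $K$, and let $x\in Q(K)$ be stable. After replacing $B$ by an alteration, there is a morphism $B\to[Q^{\rm ss}/G]$ whose generic point is isomorphic to $x$.
\end{lem}
\begin{proof}
Let $Q'$ be the product of $Q$ and the full flag scheme of $G$. Polarize it by $\cO(N)$ and a regular dominant weight $\chi$. Up to a sign convention, the weight polytope of a geometric point has vertices $N\mu+w\chi$, with $\mu$ a weight of $V$ and $w$ in the Weyl group. Its edges are parallel to roots or to differences of weights of $V$. These vectors span finitely many hyperplanes; choose an integral normal $\lambda$ for each.

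Take $\chi$ with all $\langle\lambda,w\chi\rangle\neq0$, and then $N$ large. No number $\langle\lambda,N\mu+w\chi\rangle$ vanishes, so a weight polytope containing $0$ contains it in its interior. By the Hilbert--Mumford criterion, $Q'^{\rm ss}=Q'^{\rm s}$ in every characteristic. There are finitely many polytopes, so for large $N$ this locus maps to $Q^{\rm ss}$ and contains the inverse image of $Q^{\rm s}$.

By geometric invariant theory over $\ZZ$ (\cite{Ses77}, \cite[Theorem 8.3.2]{Alp}), the stack $[Q'^{\rm s}/G]$ is proper over $\ZZ$ with finite diagonal. It therefore admits a finite surjection from a scheme $T$ \cite[Theorem 2.7]{EHKV}, which is proper over $\ZZ$. The point $x$, together with any flag, lifts to $T$ over a finite extension of $K$. Take the closure of the lift in $B\times T$, normalize it in this extension, and apply Chow's lemma.
\end{proof}

\begin{thm}\label{model}
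Let $B$ be a base with function field $K$. Let $X$ be smooth, projective and geometrically connected of dimension $d\ge1$ over $K$, with a reduced normal crossings divisor $H$. After replacing $B$ by an alteration, there are a vector bundle $\cW$ on $B$ and an embedding $X\subset\PP(\cW_K)$ with the following properties.
\begin{enumerate}
\item The closures of $\widehat X$ in $\Fl(\cW)$ and of $H$ in $\PP(\cW)$ are flat over $B$.
\item Let $\widehat Y_s$ and $H_s$ be the cycles of their fibres at a geometric point $s$ of $B$. Then $\ord_\xi\Phi(\widehat Y_s,H_s)\le2c$ for all $\xi\in\PP(\cW_s)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $W\cong K^n$ as in Proposition \ref{weight}, and let $\delta>0$ be the total degree of $\Phi=\Phi(\widehat X,H)$. The case $a=(1,\dots,1)$ shows that $\delta\le cn$. Introduce one more vector $z\in W$ and variables $u_1,\dots,u_n$ on which $\mathrm{SL}_n$ acts trivially. Put
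\[
\Theta=\Phi\cdot(u_1z_1+\dots+u_nz_n)^{cn}.
\]
By the Hilbert--Mumford criterion, a polynomial of this degree is semistable if and only if $\ord_a\le(\delta+cn)|a|/n$ for all bases and all $a\ne0$ with $\min a_j=0$. It is stable if and only if these inequalities are strict. For such $a$ we have $\ord_a\Theta=\ord_a\Phi\le c|a|$, so $\Theta$ is stable.

After an alteration, Lemma \ref{git} extends $W$ to a vector bundle $\cW$ so that the line of $\Theta$ extends to a family of semistable lines $[\Theta_s]$. A further modification, given by the Hilbert schemes, achieves the first property. Apply (R4) to a discrete valuation of $K$ centred at the image of $s$. It shows that $\Phi(\widehat Y_s,H_s)$ divides $\Theta_s$. Hence $\ord_\xi\Phi(\widehat Y_s,H_s)\le\ord_\xi\Theta_s\le(\delta+cn)/n\le2c$.
\end{proof}

\section{Tame projections}

Here we estimate the codimension of the unsuitable projections on one fibre, and afterwards choose a projection over the whole base. Fix $b\ge0$ and put
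\[
r=2d+b+1,\qquad q=2r,\qquad M=M(d,b)=2c(d+1)q^d .
\]
Let $k$ be algebraically closed with $q\ne0$ in $k$. Let $\widehat Y$, $Y$, $H$ be as in Section 1, and assume that $\ord_\xi\Phi(\widehat Y,H)\le2c$ for all $\xi$.

\begin{defi}\label{good}
A tuple $F\in(\Sym^qW)^{d+1}$ is \emph{good} if the following hold for all $\xi\in\PP(W)$.
\begin{enumerate}
\item[(a)] For every $F'\in\mathrm{GL}_{d+1}(k)\cdot F$, we have $i_\xi(Y;F'_1,\dots,F'_d)\le M$.
\item[(b)] For every $F'$ obtained by applying $\mathrm{GL}_d(k)$ to $F_0,\dots,F_{d-1}$, we have
\[
i_\xi(H;F'_1,\dots,F'_{d-1})\le M,\qquad i_\xi(\widehat Y;F'_1,\dots,F'_{d-1},J_{F'})\le M .
\]
\end{enumerate}
\end{defi}

\begin{rem}
A good tuple may have common zeros on $Y$. These occur in codimension one, so in general they cannot be avoided over a complete base.
\end{rem}

\begin{lem}\label{finite}
In the space of tuples $(G_0,\dots,G_e)$ of forms of degree $q$ on $\PP^e$, the locus where one of the sets
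\[
\{G_1=\dots=G_e=0\},\qquad\{G_1=\dots=G_{e-1}=J_G=0\}
\]
is infinite has codimension at least $r$.
\end{lem}
\begin{proof}
Since $q\ge2r-1$, the $1$-jets of $G$ at any $r$ distinct points can be prescribed independently. By Euler's formula, $J_G$ is, in an affine chart, $q$ times the determinant formed from the values and first derivatives of the $G_i$. So membership of a point in either set is a condition of codimension $e$ on the $1$-jet there. Hence the space of tuples $G$, together with $r$ distinct points of the set, has dimension at most that of the space of $G$. Its fibres over the locus in question have dimension at least $r$.
\end{proof}

\begin{prop}\label{codim}
The tuples which are not good form a subset of codimension greater than $b$.
\end{prop}
\begin{proof}
Each inequality in Definition \ref{good} depends only on $\xi$, which may be confined to a set of dimension at most $d$, and on a point of $\PP^d$ or $\PP^{d-1}$ describing the linear combinations used. As $r-2d=b+1$, it suffices to fix $\xi$, take $F'=F$, and show that each inequality fails in codimension at least $r$.

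The failure locus is a closed cone. If a closed cone meets a linear subspace in codimension at least $r$ in that subspace, then it has codimension at least $r$, because all its components pass through the origin. Choose $y$ and $P$ as in Proposition \ref{bezout}.

For $(Z,e)=(Y,d)$ or $(H,d-1)$, restrict to forms in $y_0,\dots,y_e$. By Lemma \ref{finite} and Proposition \ref{bezout}, we have $i_\xi(Z;F_1,\dots,F_e)\le2cq^e$ outside codimension $r$.

For the last inequality restrict to tuples $F=G(y_0,\dots,y_d)$. By \eqref{chain}, (R2) and (R3),
\[
i_\xi(\widehat Y;F_1,\dots,F_{d-1},J_F)=i_\xi(P;F_1,\dots,F_{d-1})+i_\xi(Y;F_1,\dots,F_{d-1},J_G(y)).
\]
The first term is at most $2cq^{d-1}$ outside a closed cone of codimension at least $r$, as one sees by restricting further to forms in $y_0,\dots,y_{d-1}$. The second is at most $2cq^{d-1}(d+1)(q-1)$ outside codimension $r$, again by Lemma \ref{finite} and Proposition \ref{bezout}. The sum of these bounds is at most $M$.
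\end{proof}

\begin{lem}\label{avoid}
Let $B$ be a base of dimension at most $b$, and let $Q\to B$ be a projective bundle. Let $\Sigma\subset Q$ be constructible of codimension greater than $b$ in every fibre, and let $\Sigma_0$ be a proper closed subset of the generic fibre. Then $Q$ contains an integral closed subscheme which is an alteration of $B$ and misses $\Sigma\cup\Sigma_0$.
\end{lem}
\begin{proof}
Let $N$ be the relative dimension. Both $\overline\Sigma$ and $\Sigma_0$ have dimension less than $N$. By prime avoidance we can choose successively $N$ ample hypersurfaces of $Q$, each containing no irreducible component of what remains of $\overline\Sigma$ or of $\Sigma_0$. Their intersection misses both sets and meets the generic fibre. Take the closure of a closed point of its generic fibre.
\end{proof}

We can now construct the projection.

\begin{thm}\label{tame}
Let $B$, $X$, $H$ be as in Theorem \ref{model}. Assume that $\dim B\le b$ and that $q$ is invertible on $B$. After replacing $B$ by an alteration, there is a finite morphism $\pi:X\to\PP^d_K$ with the following property. Let $\Delta$ be the image of the union of $H$ and the ramification divisor. Let $L\supset K$ be any field with a discrete valuation having a centre on $B$. Then the following sets of $\overline L$-points are finite, and the orbits of the inertia group on them have at most $M$ elements:
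\begin{enumerate}
\item the fibre of $\pi$ over any point of $\PP^d(L)$;
\item the intersection of $\Delta$ with any $L$-rational line through $(0:\dots:0:1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $\cW$ as in Theorem \ref{model}, and let $Q$ be the bundle of lines in $(\Sym^q\cW)^{\oplus(d+1)}$. Let $\Sigma$ be the locus of tuples which are not good for $(\widehat Y_s,H_s)$. The resultants vary algebraically on a stratification of $B$, so $\Sigma$ is constructible by Chevalley's theorem. Let $\Sigma_0$ be the locus of tuples in the generic fibre having a common zero on $X$. By Proposition \ref{codim} and Lemma \ref{avoid}, after an alteration $Q$ has a section $[F]$ which misses $\Sigma\cup\Sigma_0$. Put $\pi=(F_0:\dots:F_d)$.

Let $\cO$ be the valuation ring of $L$. Over $\cO$ the section is represented by a tuple $F$ whose reduction is good. A point of $\PP^d(L)$ extends to $\PP^d(\cO)$, so its fibre is $\{F'_1=\dots=F'_d=0\}$ for some $F'\in\mathrm{GL}_{d+1}(\cO)\cdot F$. Normalize $\Res_X$ to be primitive over $\cO$. By (R4) and condition (a), the polynomial $\Res_X(F'_1,\dots,F'_d,\ell)$ has a nonzero reduction, in which every linear factor has exponent at most $M$.

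The fibre is therefore finite, and over $\overline L$ the linear factors of this polynomial are the forms $\ell(x)$ for $x$ in the fibre. Extend the valuation to $\overline L$. By Gauss's lemma, at most $M$ points of the fibre have the same reduction in $\PP(\cW)$. The inertia group preserves reductions, which proves the first assertion.

The inverse image of a line as in the second assertion is $\{F'_1=\dots=F'_{d-1}=0\}$, where $F'$ is obtained by applying $\mathrm{GL}_d(\cO)$ to $F_0,\dots,F_{d-1}$. The same argument with condition (b) applies to its intersections with $H$ and with $\dv J_F$. Their union maps equivariantly onto the intersection of the line with $\Delta$.
\end{proof}

If the residue characteristic $p$ exceeds $M$, the inertia group acts on these sets through a product of symmetric groups of order prime to $p$. So the actions are tame.

\section{Semistable reduction}

We first make a morphism log smooth over a base, then pass to characteristic $p$, and finally make it semistable. A pair $(X,E)$, with $E\subset X$ closed, carries the log structure of functions invertible on $X^\circ=X\setminus E$. We call it an \emph{snc pair} if $X$ is regular and $E$ is a strict normal crossings divisor. We use three known facts about excellent separated log regular pairs.

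\begin{enumerate}
\item[(L1)] For units $u_0,\dots,u_j$ on $X^\circ$, the map $(u_0:\dots:u_j)$ extends to the log blow-up of the fractional ideal they generate. A suitable sequence of log blow-ups gives an snc pair. Log blow-ups are projective, log \'etale, and isomorphisms over $X^\circ$ \cite{Kat,Niz}.
\item[(L2)] If a finite \'etale cover of $X^\circ$ is tame at the generic points of $E$, the normalization of $X$ in it is Kummer \'etale over $(X,E)$ \cite[Theorem 7.6]{Ill}. If the cover is Galois, its group acts \emph{tamely}: each inertia group has order invertible in the residue field.
\item[(L3)] (Gabber, \cite[Theorem 1.1]{IT}.) Let $(X,E)$ be projective and log smooth over a log regular pair $(S,D)$. Let a finite group $G$ act on $(X,E)$ over $S$, tamely on $X$ and freely on $X^\circ$. There is an equivariant projective modification $X'\to X$ such that $(X'/G,E'/G)$ is log smooth over $(S,D)$, where $E'$ is the inverse image of $E$.
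\end{enumerate}

\begin{prop}\label{induction}
Let $B$ be a base of dimension at most $b$ whose positive residue characteristics exceed $M(d,b)$. Let $U$ be an integral $B$-scheme of finite type with geometrically integral generic fibre of dimension $d$. Then there are an alteration $B'\to B$ underlying an snc pair $(B',D')$, a projective log smooth morphism $(X',E')\to(B',D')$ with $X'$ integral, and a $B'$-morphism $X'^\circ\to U\times_BB'$ which is birational on generic fibres.
\end{prop}
\begin{proof}
We use induction on $d$. For $d=0$ this is de Jong's theorem that any proper closed subset of $B$ pulls back to the boundary of an snc pair on some alteration \cite{dJ,Tem}.

Let $d\ge1$. We may shrink $U$ and alter $B$. By Hironaka's theorem we may assume that $U_K=X\setminus H$, with $X$ and $H$ as in Theorem \ref{model}. Take $\pi$ and $\Delta$ from Theorem \ref{tame}, and regard $\PP^d$ birationally as $\mathbf A^{d-1}\times\PP^1$ by projection from $(0:\dots:0:1)$.

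Spreading out from the generic point of $\mathbf A^{d-1}_B$, we find a dense open $V\subset\mathbf A^{d-1}_B$ and a divisor $\Delta_V\subset\PP^1_V$, finite \'etale of some degree $m\geq3$ over $V$, whose generic fibre consists of the points of $\Delta$ together with $0,1,\infty$. Put $Q=\PP^1_V\setminus\Delta_V$. After shrinking $V$, the map $\pi$ gives a finite \'etale cover $Q'\to Q$ with a birational morphism $Q'\to U$.

The induction hypothesis for $V$ provides $(B',D')$ and a projective log smooth pair $(Y,E_Y)$ over it, with a morphism $Y^\circ\to V$. Let $Y_1^\circ\to Y^\circ$ be the minimal connected Galois cover splitting $\Delta_V$, and let $G$ be its group. By the second assertion of Theorem \ref{tame}, it is tame at the generic points of $E_Y$. By (L2), the normalization $Y_1$ is log smooth over $B'$, and $G$ acts tamely on it.

The $m$ sections define a morphism $Y_1^\circ\to M_{0,m}$. Their cross-ratios $\lambda$ are units on $Y_1^\circ$ and are permuted by $G$. Let $Y_2\to Y_1$ be the log blow-up of the product of the fractional ideals $(1,\lambda)$. The cross-ratios embed $\overline M_{0,m}$ in a product of projective lines over $\ZZ$ \cite{GHP}. So we obtain a morphism of log schemes $Y_2\to\overline M_{0,m}$, equivariant for $G\to S_m$.

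Let $C\to Y_2$ be the pullback of the universal pointed curve. It is projective and log smooth, and $C^\circ=Q\times_VY_1^\circ$. The action of $S_m$ on the universal curve extends the action of $G$ from $C^\circ$ to $C$. This action is free on $C^\circ$. It is tame on $C$, since its inertia groups are subgroups of those on $Y_1$. By (L3) we get a projective log smooth pair $C_1$ over $B'$ with a birational morphism $C_1^\circ\to Q\times_VY^\circ$.

The pullback of $Q'$ to $C_1^\circ$ is a finite \'etale cover. It is connected because $U_K$ is geometrically integral. By the first assertion of Theorem \ref{tame}, it is tame along the boundary. By (L2), the normalization $X'$ of $C_1$ in it has the required properties.
\end{proof}

\begin{defi}
Let $f:X\to B$ be a surjective projective morphism of integral schemes with geometrically integral generic fibre, and let $Z\subsetneq X$ be closed. A \emph{log smooth reduction} of $(f,Z)$ consists of an alteration $B'\to B$, a projective modification $X'$ of the main component of $X\times_BB'$, and snc pairs $(X',E')$ and $(B',D')$ such that $(X',E')\to(B',D')$ is log smooth and the inverse image of $Z$ is a union of components of $E'$.

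It is \emph{semistable} if, moreover, the local equations of the components of $D'$ pull back, up to units, to products of pairwise disjoint sets of local equations of components of $E'$.
\end{defi}

In the next three theorems $f$ and $Z$ are as in this definition, $d$ is the dimension of the generic fibre, and $b=\dim B$.

\begin{thm}\label{main}
Suppose that $B$ is flat and projective over $\Lambda$ and that its positive residue characteristics exceed $M(d,b)$. Then $(f,Z)$ has a log smooth reduction.
\end{thm}
\begin{proof}
After blowing up we may assume that $Z$ is the support of a Cartier divisor. Embed $X$ in a projective space over $\Lambda$ so that it lies in no coordinate hyperplane. Let $U$ be the complement of $Z$ and these hyperplanes, and apply Proposition \ref{induction}. The ratios of the coordinates are units on $X'^\circ$. By (L1), after log blow-ups $X'$ maps to $X$ and $(X',E')$ is an snc pair. The inverse image of $Z$ is a divisor disjoint from $X'^\circ$.
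\end{proof}

Note that if $Z$ contains the inverse image of a closed subset $T\subset B$, then $D'$ contains the inverse image of $T$. Indeed, $X'^\circ$ meets every fibre over $B'^\circ$.

\begin{thm}\label{field}
Suppose that $B$ is projective over a perfect field $k$ of characteristic $p>M(d,b+1)$. Then $(f,Z)$ has a log smooth reduction.
\end{thm}
\begin{proof}
Again we may assume that $Z$ is the support of a Cartier divisor. The variety $B$ is birational to a projective hypersurface. Lifting its equation gives a base $\widetilde B$ of dimension $b+1$ over the Witt vectors of $k$. It has a point $\eta$ whose local ring $\cO$ is a discrete valuation ring with residue field $k(B)$.

The generic fibre of $f$ is birational to a geometrically integral projective hypersurface over $k(B)$. Lift its equation to $\cO$ and take the closure $\widetilde X\to\widetilde B$. This morphism has geometrically integral generic fibre. It is smooth at the generic point $\zeta$ of the fibre over $\eta$, and $\zeta$ has residue field $k(X)$.

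Choose a projective embedding of $X$ whose hyperplane $x_0=0$ contains $Z$ but not $X$. Lift the functions $x_j/x_0$ to the local ring of $\zeta$, and replace $\widetilde X$ by the closure of their graph. Do the same for an embedding of $B$. These modifications change nothing at $\zeta$ and $\eta$, and now the closures of these points map to $X$ and $B$. Apply Theorem \ref{main}, taking as closed subset the union of $\{x_0=0\}$ and the inverse image of $\overline{\{\eta\}}$. We obtain $f':(X',E')\to(B',D')$.

Let $B_1$ be a component of $D'$ whose generic point lies over $\eta$. It is an alteration of $B$. The base change of $\widetilde X$ to the local ring of $B'$ along $B_1$ is regular at the generic point of its closed fibre, so $X'$ is isomorphic to it there. The closure of this point is a component $X_1$ of $E'$, of multiplicity one in $f'^*B_1$. It is a modification of the main component of $X\times_BB_1$. The other components of $E'$ and $D'$ cut out snc pairs $(X_1,E_1)$ and $(B_1,D_1)$, and $E_1$ contains the inverse image of $Z$.

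Locally, an equation of $B_1$ pulls back to the product of an equation $x$ of $X_1$ and a monomial in the equations of the other components. This relation eliminates $d\log x$ from the relative log differentials, so
\[
\Omega^{\log}_{X_1/B_1}\cong\Omega^{\log}_{X'/B'}|_{X_1}.
\]
This sheaf is locally free of rank $d=\dim X_1-\dim B_1$. Hence the pullback of $\Omega^{\log}_{B_1/k}$ is a subbundle of $\Omega^{\log}_{X_1/k}$. Both pairs are log smooth over $k$, so $(X_1,E_1)\to(B_1,D_1)$ is log smooth.
\end{proof}

We arrive at the conjecture of Abramovich and Karu.

\begin{thm}\label{semistable}
Let $k$ be an algebraically closed field of characteristic $p>M(d,b+1)$. Suppose that $B$ is projective over $k$, or flat and projective over a complete discrete valuation ring of characteristic zero with residue field $k$. Then $(f,Z)$ has a semistable reduction.
\end{thm}
\begin{proof}
In the second case add the closed fibre to $Z$. Take a log smooth reduction $X'\to B'$. By \cite[Theorem 2.7]{ALT}, any map of rational cone complexes becomes semistable after a projective subdivision and a passage to sublattices in the target, and a projective subdivision of the induced source. As in \cite[\S4]{ALT}, this yields a semistable projective morphism $\mathcal X\to\mathcal B$. Here $\mathcal B$ is a regular stack with snc boundary $\sum\mathcal D_i$, obtained from $B'$ by log blow-ups and root constructions, and $\mathcal X$ is a log blow-up of the saturated base change of $X'$.

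We replace $\mathcal B$ by a scheme, by the slicing argument of Kresch and Vistoli \cite{KV}. The stabilizers of $\mathcal B$ are finite diagonalizable and act faithfully on $\bigoplus\cO(\mathcal D_i)$. Let $\mathcal P$ be the fibre product over $\mathcal B$ of $b+1$ copies of the projective bundle of $\cO\oplus\bigoplus\cO(\mathcal D_i)$, and let $N$ be its relative dimension. The stabilizers act freely on the open torus of each factor. So the locus of $\mathcal P$ with nontrivial stabilizer has dimension less than $N$.

The coarse space of $\mathcal P$ is projective. Intersect it with $N$ general very ample hypersurfaces, chosen general on the closed fibre in the case of a valuation ring. The intersection surjects onto $B'$, is generically finite over it, and misses the above locus. By Bertini's theorem it is regular and transversal to the boundary strata. (Over a valuation ring it suffices to check this at closed points, which lie on strata smooth over $k$.)

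Let $B''$ be a component dominating $B'$. The equations of the $\mathcal D_i$ are locally part of a regular system of parameters on $B''$. Hence $\mathcal X\times_{\mathcal B}B''\to B''$ is a semistable morphism of projective schemes, as required.
\end{proof}

\section{Comparison with the results of Mumford and Temkin}

We close by placing the two halves of the proof beside the results nearest to them.

Mumford \cite{Mum} showed that asymptotic Chow semistability restricts the local rings of a variety, and in particular bounds their multiplicities by $(d+1)!$. The local theory has been developed by Ma and Smirnov \cite{MS}. Theorem \ref{model} has a larger constant. In exchange it needs no stability hypothesis, it holds over a base of any dimension, and it controls a given divisor and the polar divisors. It places no restriction on the residue characteristics.

Temkin's theorem on morphisms \cite{Tem} produces a log smooth morphism of snc pairs $X'\to B'$ in every characteristic, where $X'\to X$ and $B'\to B$ are alterations whose degrees involve only residue characteristics. There the function field of $X'$ may be larger than that of $X\times_BB'$. Theorems \ref{main} and \ref{field} remove this extension above our bound, but give no control of the degree of $B'\to B$. A wildly ramified alteration of the base can be necessary for every $p$, already for curves over a trait.

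When $B$ is a point, the conclusion of Theorem \ref{semistable} is a weak resolution of singularities. Resolution is known in dimension at most three \cite{CP}, and results in all dimensions have been announced in \cite{Hu,Tian}. We have used none of these works.

\end{document}
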